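\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\x}{\mathbf{x}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\FPT}{\mathsf{FPT}}
\newcommand{\Wone}{\mathsf{W[1]}}
\newcommand{\Vacate}{\textnormal{\textsc{Vacate}}}
\newcommand{\Obtain}{\textnormal{\textsc{Obtain}}}
\newcommand{\Serve}{\textnormal{\textsc{Serve}}}

\title{\bfseries Tight Approximation Bounds for Welfare Objectives Beyond Nash}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $p$-mean of the agents' values is a standard measure of how fair and efficient an allocation of indivisible goods is. It gives utilitarian welfare at $p=1$ and Nash social welfare at $p=0$, and it approaches egalitarian welfare as $p\to-\infty$. Constant-factor approximations are known for every fixed $p\in[0,1]$. For negative $p$, the known ratios are polynomial in the number of agents $n$ or the number of goods, even for additive valuations.

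We determine the polynomial-time approximability of this range. For every fixed $p<0$ and $\varepsilon>0$, we give a deterministic polynomial-time $O(n^{\varepsilon})$-approximation for monotone submodular valuations in the value oracle model. The algorithm also applies to egalitarian welfare, where the best published polynomial-time ratio in terms of $n$ is $O(\sqrt n)$. It is combinatorial, and is based on a recursive search over alternating paths.

We also prove a matching lower bound. For every fixed finite $p<0$, however close to zero, there is no polynomial-time $n^{o(1)}$-approximation for additive valuations unless $\FPT=\Wone$. Under this assumption, Nash social welfare is the most inequality-averse finite $p$-mean that admits a constant-factor approximation.
\end{abstract}

\section{Introduction}

A common way to reconcile fairness with efficiency is to maximize a single function of the agents' values. Standard axioms (monotonicity, symmetry, continuity, independence of unconcerned agents, independence of a common scale, and the Pigou--Dalton transfer principle) single out the \emph{$p$-means} with $p\le 1$ \citep{Moulin}. The smaller $p$ is, the more weight the objective puts on the agents who are worst off. The arithmetic, geometric and harmonic means correspond to $p=1$, $0$ and $-1$.

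For indivisible goods, the geometric mean, or \emph{Nash social welfare}, has a well-developed algorithmic theory. \citet{CG} gave a constant-factor approximation for additive valuations. \citet{BKV} obtained the ratio $1.45$ with a combinatorial algorithm that moves goods along alternating paths, and they proposed submodular valuations as a direction for further work. Their ratio was recently improved by a small constant \citep{Vis}. For submodular valuations, \citet{LV} gave a constant-factor approximation, and \citet{BFHLZ} reached $3.56+\varepsilon$.

Much less is known about negative $p$. \citet{BBKS} and \citet{CGM} gave $O(n)$-approximations for $n$ agents with subadditive valuations. A constant is achievable with demand queries when the valuations are identical \citep{BSun}. Most of the attention has gone to the limit $p=-\infty$, known as max-min allocation or the Santa Claus problem \citep{BD,BS}. With $m$ goods, \citet{CCK} gave a polynomial-time $O(m^\varepsilon)$-approximation for additive valuations, and \citet{BMR} extended it to submodular valuations. In terms of $n$ alone, \citet{CFHLZ} recently obtained $O(\sqrt n)$ for both classes, matching the integrality gap of the configuration LP.

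These max-min algorithms apply to finite $p<0$ at the cost of a factor $n^{1/|p|}$. For $-1\le p<0$, this does not improve on $O(n)$. In the other direction, we are not aware of any superconstant hardness result for additive valuations and finite $p$. The approximability of the harmonic mean, for example, could have been anywhere between constant and linear. This paper closes the gap for every finite $p<0$.

\paragraph{Our contributions}
\begin{itemize}
\item We give a polynomial-time \emph{$O(n^\varepsilon)$-approximation} for every fixed $p\in[-\infty,0)$ and $\varepsilon>0$, for monotone submodular valuations (Theorem~\ref{thm:alg}). In quasi-polynomial time the ratio is polylogarithmic in $n$. Neither ratio depends on the number of goods.

\item We prove a \emph{matching lower bound}. For every fixed finite $p<0$, no polynomial-time algorithm has ratio $n^{o(1)}$ unless $\FPT=\Wone$. This holds for additive valuations with polynomially bounded values (Theorem~\ref{thm:hard}). Constant-factor approximability therefore ends exactly at Nash social welfare (Corollary~\ref{cor:threshold}).

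\item The algorithm solves a \emph{more general problem}, in which each agent has a menu of target values with arbitrary positive costs (Theorem~\ref{thm:targets}).
\end{itemize}

\paragraph{Our techniques}
The algorithm satisfies an agent with one large good or with many small goods. To obtain a good, an agent shifts other agents along an alternating path. It may first ask one of them to give up its large good and collect small goods recursively. Agents that collect small goods aim for only a small fraction of their targets, so the deep levels of the recursion contribute little. We bound the expense of the recursion by an estimate derived from an optimal allocation. This estimate is superadditive, and it grows slowly even when the algorithm makes choices unrelated to the optimum. These two properties take the place of a linear programming relaxation.

Several ingredients come from earlier work. The division into heavy and light agents, and the use of phases that shrink the set of unsatisfied agents, follow \citet{CCK}. Recursive greedy selection by density is familiar from the directed Steiner tree algorithm of \citet{Charikar}. Multiplicative penalties are standard in online load balancing \citep{AAFPW}.

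The lower bound goes through the problem of finding a high-degree tree in a layered graph. \citet{BCG} introduced this problem in the study of max-min allocation; see \citet{BR} for algorithms and \citet{Bamas} for lift-and-project integrality gaps. We encode a clique instance in such a graph by means of short fingerprints of the chosen vertices. An inconsistent choice makes many paths end at the same leaf, which a tree cannot accommodate. Vertices are represented by short permutations, a device related to the permutation problems of \citet{LMS}. For finite $p$, a good allocation may treat many agents badly, so it need not be a high-degree tree. We scale the valuations layer by layer so that it always contains one.

\section{Preliminaries}

\subsection{The Fair Division Model}

\paragraph{Problem instance}
There are $n\ge2$ agents and $m$ goods. Agent $i$ has a monotone valuation $v_i:2^{[m]}\to\mathbb Z_{\ge0}$ with $v_i(\emptyset)=0$, given by a value oracle. We write $v_i(j)=v_i(\{j\})$ and $v_i(j\mid S)=v_i(S\cup\{j\})-v_i(S)$. The valuation is \emph{submodular} if $v_i(j\mid S)\ge v_i(j\mid S')$ whenever $S\subseteq S'$, and \emph{additive} if $v_i(S)=\sum_{j\in S}v_i(j)$. The size of an instance $\mathcal I$ is $|\mathcal I|=n+m+\log(1+\max_i v_i([m]))$. All logarithms are to base two.

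We use two standard properties of monotone submodular valuations. For all sets $O$ and $S$,
\begin{equation}\label{eq:sub1}
\sum_{j\in O}v_i(j\mid S)\ge v_i(O)-v_i(S).
\end{equation}
For distinct goods $j_1,\dots,j_s$ and any $I\subseteq[s]$,
\begin{equation}\label{eq:sub2}
v_i(\{j_b:b\in I\})\ge\sum_{b\in I}v_i(j_b\mid\{j_1,\dots,j_{b-1}\}).
\end{equation}

\paragraph{Allocation}
An allocation $\x=(\x_1,\dots,\x_n)$ consists of disjoint bundles. By monotonicity, leftover goods can be handed out arbitrarily.

\subsection{Welfare Notions}

For $p\ne0$, the \emph{$p$-mean welfare} of $\x$ is
\[
\M_p(\x)=\Big(\frac1n\sum_{i=1}^n v_i(\x_i)^p\Big)^{1/p}.
\]
If $p<0$ and some agent has value zero, then $\M_p(\x)=0$. The limiting cases are the Nash social welfare $\M_0(\x)=(\prod_i v_i(\x_i))^{1/n}$ and the egalitarian welfare $\M_{-\infty}(\x)=\min_i v_i(\x_i)$. An allocation is a \emph{$\rho$-approximation} if its welfare is at least $1/\rho$ times the maximum. Finite values of $p$ are fixed rational numbers throughout.

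\subsection{Complexity Assumption}

The assumption $\FPT\ne\Wone$ is equivalent to the following statement \citep{DF}: there is no computable function $f$ such that the existence of a $k$-clique in a graph on $\nu$ vertices can be decided in time $f(k)\nu^{O(1)}$. As usual in this setting, the $o(1)$ term in an approximation ratio $n^{o(1)}$ is a computable function that decreases to zero.

\section{Main Results}

\paragraph{Algorithmic result}

\begin{theorem}\label{thm:alg}
Fix $p\in[-\infty,0)$. For monotone submodular valuations and every integer $D\ge1$, there is a deterministic algorithm that runs in time $|\mathcal I|^{O(D)}$ and approximates the maximum $p$-mean welfare within a factor
\[
O\big(n^{1/D}(\log n)^{4+1/|p|}\big),
\]
where the constant depends only on $p$. In particular, for every fixed $\varepsilon>0$ there is a polynomial-time $O(n^\varepsilon)$-approximation.
\end{theorem}

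We derive this from a result on the following \emph{target problem}. Each agent $i$ has an explicitly listed menu $T_i$ of positive integer \emph{targets}, and each $t\in T_i$ has a positive integer \emph{cost} $c_i(t)$. A vector $(t_1,\dots,t_n)\in T_1\times\dots\times T_n$ is \emph{attainable} if some allocation gives every agent $i$ value at least $t_i$. Let $\OPT$ be the minimum of $\sum_i c_i(t_i)$ over attainable vectors. For this problem, $|\mathcal I|$ includes the encoding length of the menus and costs.

\begin{theorem}\label{thm:targets}
For monotone submodular valuations and every integer $D\ge1$, there is a deterministic algorithm for the target problem with running time $|\mathcal I|^{O(D)}$ and the following guarantee. It either correctly reports that no vector is attainable, or returns targets $t_i\in T_i$ and an allocation $\x$ such that
\[
\sum_i c_i(t_i)\le O(\log n)\cdot\OPT
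\qquad\text{and}\qquad
v_i(\x_i)\ge t_i/\alpha\quad\text{for all }i,
\]
where $\alpha=O(n^{1/D}\log^4 n)$.
\end{theorem}

Section~\ref{sec:alg} describes the algorithm, and Section~\ref{sec:analysis} proves both theorems.

\paragraph{Hardness result}

\begin{theorem}\label{thm:hard}
Fix a finite $p<0$ and assume $\FPT\ne\Wone$. For additive valuations, no polynomial-time algorithm approximates the maximum $p$-mean welfare within $n^{o(1)}$. Moreover, no algorithm that is given $\varepsilon>0$ computes an $n^\varepsilon$-approximation in time $f(\varepsilon)|\mathcal I|^{O(1)}$, for any computable $f$. Both statements hold even if $m$ and all values are polynomially bounded in $n$.
\end{theorem}

The proof is in Section~\ref{sec:hard}.

\begin{remark}
Theorem~\ref{thm:hard} shows that the exponent of the running time in Theorem~\ref{thm:alg} has to grow as $\varepsilon\to0$. Conversely, Theorem~\ref{thm:alg} with $D=\lceil\log n\rceil$ gives a polylogarithmic ratio in quasi-polynomial time. Thus the problem is not NP-hard to approximate within superpolylogarithmic factors, unless all of NP has quasi-polynomial algorithms. This is the reason for using a parameterized assumption.
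\end{remark}

\paragraph{The threshold at Nash social welfare}

\begin{corollary}\label{cor:threshold}
Fix a finite $p\le1$ and assume $\FPT\ne\Wone$. For additive valuations, and also for monotone submodular valuations, $p$-mean welfare has a polynomial-time constant-factor approximation if and only if $p\ge0$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:hard} covers $p<0$, and the constant-factor approximation of \citet{LV} covers $p=0$. For $0<p\le1$, each function $v_i^p$ is monotone and submodular. The greedy algorithm of \citet{LLN} therefore approximates $\max_\x\sum_i v_i(\x_i)^p$ within a factor $2$, which gives the ratio $2^{1/p}$.
\end{proof}

\section{Our Algorithm}\label{sec:alg}

This section presents the algorithm for the target problem. Its parameters are
\[
h=\lfloor\log n\rfloor+1,\qquad
\lambda=2h(h+10),\qquad
\delta=\frac1{256\lambda\lceil n^{1/D}\rceil},\qquad
\alpha=\frac{50\lambda}{\delta},\qquad
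\eta=\frac1{1000n}.
\]
Thus $\alpha=O(n^{1/D}\log^4n)$.

\subsection{Terminology}

\paragraph{Large and small goods}
A good $j$ is \emph{large} for $(i,t)$ if $v_i(j)\ge t/\alpha$, and \emph{small} for $(i,t)$ otherwise. The pair $(i,j)$ is \emph{usable} if $j$ is large for $(i,t)$ for some $t\in T_i$. In that case, $c(i,j)$ denotes the least cost of such a target.

\paragraph{States of the agents}
The algorithm maintains an allocation in which each agent is in one of three states.
\begin{itemize}
\item A \emph{waiting} agent holds nothing.
\item A \emph{matched} agent $i$ holds a single good $g(i)$, and $(i,g(i))$ is usable. Its target is a cheapest one for which $g(i)$ is large. We call $g(i)$ a matched good.
\item A \emph{collector} $i$ has a target $t_i$ and holds goods that are small for $(i,t_i)$. Its \emph{history} $S_i$ is the set of all goods it has received since it last became a collector, including those later taken away.
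\end{itemize}
A good held by nobody is \emph{free}. When a collector $i$ receives a good $j$, that good gets the \emph{weight}
\[
a_{ij}=\frac{v_i(j\mid S_i)}{\delta t_i},
\]
computed before $j$ is added to $S_i$. A collector receives goods only while $v_i(S_i)<\delta t_i$. Hence
\begin{equation}\label{eq:weights}
a_{ij}\le\frac1{\alpha\delta}=\frac1{50\lambda}
\qquad\text{and}\qquad
\sum_{j\in S_i}a_{ij}\le2 .
\end{equation}

\paragraph{Penalties, the bill, and the potential}
The algorithm runs in phases, each with a scaling factor $\sigma>0$. Every collector has a \emph{penalty} $\phi_i\in[\eta,1]$, which grows as it loses goods. Other agents have $\phi_i=0$.

Each phase keeps a \emph{bill} and a set of \emph{open} pairs. Whenever an agent $i$ is matched to a good $j$ and $(i,j)$ is not open, the pair is opened and $c(i,j)$ is added to the bill. All current matched pairs are open. The \emph{potential} is
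\[
\Psi=\sum_i\phi_i+\sigma\cdot\mathrm{bill}.
\]
Penalties and the bill never decrease during a phase. The \emph{expense} of an operation is the increase in $\Psi$ that it causes.

\paragraph{Alternating paths}
An \emph{alternating path} from a good $j$ is a sequence $j=j_0,k_1,j_1,\dots,k_s,j_s$ with $s\ge0$ and distinct goods. We require that $k_b$ is matched to $j_{b-1}$, that $(k_b,j_b)$ is usable, and that $j_s$ is not a matched good.

To \emph{shift} along the path, first check whether a collector $k$ holds $j_s$. If so, take $j_s$ away from $k$ and set
\begin{equation}\label{eq:update}
\phi_k\leftarrow\min\{1,\,(1+\lambda a_{kj_s})\phi_k\}.
\end{equation}
Then match each $k_b$ to $j_b$. After the shift, $j$ is free.

\subsection{Description of the Algorithm}

There are three procedures. A procedure with several options simulates each one on a copy of the current state, and then executes the best. If no option succeeds, the procedure fails and its expense is $\infty$. The argument $r$ bounds the depth of the recursion.

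\begin{description}
\item[$\Vacate(j)$.] Shift along an alternating path from $j$ of least expense. This is a shortest path computation.

\item[$\Obtain(j,r)$, for $r\ge1$.] Execute the least expensive of the following options:
\begin{itemize}
\item $\Vacate(j)$;
\item $\Serve(k,t,r-1)$ followed by $\Vacate(j)$, for a matched agent $k$ and $t\in T_k$.
\end{itemize}

\item[$\Serve(i,t,r)$, for $r\ge0$ and a waiting or matched agent $i$.]\leavevmode
\begin{enumerate}
\item Free the good of $i$, if it has one. Make $i$ a collector with $t_i=t$, $S_i=\emptyset$ and $\phi_i=\eta$. Add $c_i(t)$ to the bill.
\item If $r=0$, set $\phi_i=1$ and return.
\item While $v_i(S_i)<\delta t$, consider the goods $j$ that are small for $(i,t)$ and have $v_i(j\mid S_i)>0$. Choose one that minimizes the expense of $\Obtain(j,r)$ divided by $v_i(j\mid S_i)$. Execute $\Obtain(j,r)$ and give $j$ to $i$.
\end{enumerate}
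\end{description}

A \emph{run} with budget $V$ starts with all agents waiting. It repeats the following phase until no agent is waiting.
\begin{enumerate}
\item Let $u$ be the number of waiting agents, and set $\sigma=u/(1000V)$. Reset the bill to zero and the penalty of every collector to $\eta$. Let the open pairs be exactly the current matched pairs.
\item While more than $u/4$ agents are waiting, execute the least expensive of the following \emph{steps}, over all waiting agents $i$:
\begin{itemize}
\item $\Serve(i,t,D)$, for $t\in T_i$;
\item $\Obtain(j,D+1)$ followed by matching $i$ to $j$, for a usable pair $(i,j)$.
\end{itemize}
Abort the run if no step succeeds.
\item Abort the run if $\Psi\ge u/4$. Otherwise, every collector with $\phi_i=1$ frees its goods and becomes waiting.
\end{enumerate}
The algorithm tries all powers of two $V\le2\sum_i\max_{t}c_i(t)$ in increasing order. It returns the result of the first run that is not aborted. If all runs are aborted, it reports that no vector is attainable.

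\section{Proofs of Theorems~\ref{thm:alg} and~\ref{thm:targets}}\label{sec:analysis}

Section~\ref{sec:correct} shows that a completed run gives the required output. Sections~\ref{sec:estimate} and~\ref{sec:expense} show that a run with $V\ge\OPT$ is never aborted.

\subsection{Correctness and Running Time}\label{sec:correct}

\begin{lemma}\label{lem:correct}
A run has at most $h$ phases. If it is not aborted, its output satisfies $v_i(\x_i)\ge t_i/\alpha$ for every agent $i$, and $\sum_i c_i(t_i)\le250hV$.
\end{lemma}

\begin{proof}
At the end of a completed phase, at most $\Psi<u/4$ collectors have penalty one. The next phase therefore starts with fewer than $u/2$ waiting agents. Since $n<2^h$, there are at most $h$ phases.

The value guarantee holds for matched agents by definition. Let $i$ be a collector in the output. Its last call to $\Serve$ had $r\ge1$, so its history has total weight at least one. It ended the phase of that call, and every later phase, with $\phi_i<1$.

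Suppose that $i$ lost goods of total weight $\ell$ in one of these phases. We have $1+y\ge2^y$ for $0\le y\le1$, so \eqref{eq:weights} and \eqref{eq:update} give $\eta2^{\lambda\ell}<1$. Thus $\lambda\ell<\log(1000n)<h+10$, that is, $\ell<1/(2h)$. Over all phases, $i$ loses weight at most $1/2$. By \eqref{eq:sub2}, $v_i(\x_i)\ge\delta t_i/2\ge t_i/\alpha$.

The cost of each agent's final target was added to the bill in some phase. The bill of a completed phase is less than $u/(4\sigma)=250V$, which gives the bound on the total cost.
\end{proof}

\begin{lemma}\label{lem:time}
The algorithm runs in time $|\mathcal I|^{O(D)}$.
\end{lemma}

\begin{proof}
A call to $\Serve$ has at most $m$ iterations, each of which examines at most $m$ goods. A call with depth argument $r$ thus makes $O(m^2\sum_k|T_k|)$ calls with argument $r-1$, and does polynomial additional work. There are polynomially many runs, phases and steps. Every penalty is either one or $\eta$ times a product of at most $m$ factors from \eqref{eq:update}, so all numbers have polynomial length.
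\end{proof}

\subsection{An Estimate from the Optimal Allocation}\label{sec:estimate}

Fix an attainable vector $(t_i^*)$ of cost $\OPT$ and an allocation $(O_1,\dots,O_n)$ that attains it. Agent $i$ is \emph{heavy} if $O_i$ contains a good that is large for $(i,t_i^*)$. In that case, fix such a good $g^*(i)$. The other agents are \emph{light}, and $L$ is the set of light agents. For $Z\subseteq L$, write $O(Z)=\bigcup_{i\in Z}O_i$.

The following definitions depend on the current state within a phase, and are used only in the analysis.

\paragraph{Prices}
For a usable pair, let $w(i,j)=0$ if the pair is open and $w(i,j)=\sigma c(i,j)$ otherwise. The \emph{price} of a good $j$ held by a collector $k$ is $\pi(j)=\lambda a_{kj}\phi_k$. All other goods have price zero, and $\pi(Y)=\sum_{j\in Y}\pi(j)$. Taking $j$ away from a collector has expense at most $\pi(j)$. By \eqref{eq:weights},
\begin{equation}\label{eq:prices}
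\pi(j)\le\frac1{50}\qquad\text{and}\qquad\pi([m])\le2\lambda\Psi .
\end{equation}

\paragraph{Plans}
A \emph{plan} for a set of goods $Y$ is a pair $(Z,\mu)$, where $Z\subseteq L$ and $\mu$ assigns distinct goods outside $Y$, through usable pairs, to all matched agents outside $Z$. It describes a way to clear $Y$ once the agents in $Z$ no longer need a large good. Write
\[
w(\mu)=\sum_k w(k,\mu(k)),\qquad \pi(\mu)=\sum_k\pi(\mu(k)).
\]
An agent with $\mu(k)=g(k)$ contributes zero to both sums.

\paragraph{The estimate}
For $i\in L$, let $f_i=\sigma c_i(t_i^*)+\eta$. This is the expense of the first line of $\Serve(i,t_i^*,r)$. Write $f(Z)=\sum_{i\in Z}f_i$. Define $H_0(Z)=2f(Z)+|Z|$ and, for $r\ge1$,
\begin{align*}
G_r(Y)&=\min_{\text{plans $(Z,\mu)$ for $Y$}}\big\{\pi(Y)+\pi(\mu)+w(\mu)+2H_{r-1}(Z)\big\},\\
H_r(Z)&=2f(Z)+8\delta\,G_r(O(Z)).
\end{align*}
An empty minimum is $\infty$. Both functions vanish on the empty set. We will show that $G_r$ bounds the expense of $\Obtain$ and that $H_r$ bounds the expense of $\Serve$.

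\begin{lemma}[Splitting a plan]\label{lem:split}
Let $(Z,\mu)$ be a plan for $Y$, and let $Y_1,\dots,Y_s$ be disjoint subsets of $Y$. There are plans $(Z_b,\mu_b)$ for the sets $Y_b$ with the following properties.
\begin{enumerate}
\item[(a)] The sets $Z_b$ are disjoint sets of matched agents in $Z$, and $|Z_b|\le|Y_b|$.
\item[(b)] There are disjoint sets $A_b$ of matched agents outside $Z$ such that $\mu_b$ agrees with $\mu$ on $A_b$ and with $g$ elsewhere.
\end{enumerate}
If $Z$ contains no matched agent, then for every $j\in Y$ there is a good $j'$, either $j$ itself or a good assigned by $\mu$, such that $\Vacate(j)$ has expense at most $w(\mu)+\pi(j')$.
\end{lemma}

\begin{proof}
Consider the partial map on goods that sends $g(k)$ to $\mu(k)$ for each matched agent $k\notin Z$. It is injective, and its image avoids $Y$. Iterating it from the goods of $Y$ therefore gives finite, simple and pairwise disjoint paths. Each path ends at a good that is not matched, or at the good of a matched agent in $Z$.

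Let $A_b$ be the set of agents outside $Z$ whose matched goods lie on paths from $Y_b$. Let $Z_b$ be the set of agents in $Z$ whose matched goods end these paths. Define $\mu_b$ as in (b). The agents in $A_b$ receive distinct goods on these paths and outside $Y_b$. Every other matched agent outside $Z_b$ keeps a good that is not on these paths. Hence $(Z_b,\mu_b)$ is a plan for $Y_b$, and (a) and (b) follow from the disjointness of the paths.

If $Z$ contains no matched agent, the path from $j$ is an alternating path. Its last good $j'$ gives the final assertion.
\end{proof}

\begin{lemma}[Superadditivity]\label{lem:super}
If $Z_1,\dots,Z_s$ are disjoint subsets of $Z\subseteq L$, then $\sum_bH_r(Z_b)\le H_r(Z)$. If $Y_1,\dots,Y_s$ are disjoint subsets of $Y$, then $\sum_bG_r(Y_b)\le G_r(Y)$.
\end{lemma}

\begin{proof}
The statement is clear for $H_0$. Suppose it holds for $H_{r-1}$, and split an optimal plan $(Z,\mu)$ for $Y$ using Lemma~\ref{lem:split}. Property (b) gives
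\[
\sum_b\big(\pi(\mu_b)+w(\mu_b)\big)\le\pi(\mu)+w(\mu).
\]
Property (a) gives $\sum_bH_{r-1}(Z_b)\le H_{r-1}(Z)$. Since also $\sum_b\pi(Y_b)\le\pi(Y)$, the statement holds for $G_r$. It follows for $H_r$ because the bundles $O_i$ are disjoint.
\end{proof}

\begin{lemma}[Stability]\label{lem:stable}
Compare the state just before a call to $\Serve$ with the state at the start of one of its iterations, or at its end. Mark quantities in the later state with primes, and let $E$ be the expense incurred in between. Then, for all $j$, $Y$ and $r\ge1$,
\[
\pi'(j)\le\pi(j)+E\qquad\text{and}\qquad G'_r(Y)\le G_r(Y)+4\lambda E .
\]
\end{lemma}

\begin{proof}
Suppose a collector $k$ holds $j$ in the later state. Either $k$ already held $j$, with the same weight, or $k$ became a collector during the call, in which case $\phi_k=0$. In both cases,
\[
\pi'(j)-\pi(j)\le\lambda a_{kj}(\phi'_k-\phi_k).
\]
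We have $\sum_k(\phi_k'-\phi_k)\le E$. Together with \eqref{eq:weights}, this gives the first inequality, and also
\[
\Delta:=\sum_j\max\{0,\pi'(j)-\pi(j)\}\le2\lambda E .
\]

No new agent becomes matched during the call, and $w$ does not increase. A plan $(Z,\mu)$ for $Y$ therefore remains a plan when $\mu$ is restricted to the agents that are still matched. Since $\mu$ is injective and avoids $Y$, the sum $\pi(Y)+\pi(\mu)+w(\mu)$ increases by at most $\Delta$.

We show by induction that $G'_r(Y)\le G_r(Y)+2\Delta$. This holds for $r=1$ because $H_0$ does not change. For $r>1$, the induction hypothesis gives $H'_{r-1}(Z)\le H_{r-1}(Z)+16\delta\Delta$. Hence $G'_r(Y)\le G_r(Y)+\Delta+32\delta\Delta\le G_r(Y)+2\Delta$.
\end{proof}

\subsection{Bounding the Expense}\label{sec:expense}

\begin{lemma}\label{lem:expense}
In every state, the following hold.
\begin{enumerate}
\item[(a)] For $r\ge1$, the expense of $\Obtain(j,r)$ is at most $G_r(\{j\})$.
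\item[(b)] For $r\ge0$ and a light agent $i$ that is waiting or matched, the expense of $\Serve(i,t_i^*,r)$ is at most $H_r(\{i\})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (b) is immediate for $r=0$. Assume (b) for $r-1$. We prove (a) and then (b) for $r$, and we may assume that the claimed bounds are finite.

For (a), take an optimal plan $(Z,\mu)$ for $\{j\}$. By Lemmas~\ref{lem:split} and~\ref{lem:super}, we may assume that $Z$ is empty or consists of one matched agent. If $Z$ is empty, Lemma~\ref{lem:split} bounds the expense of $\Vacate(j)$ by $w(\mu)+\pi(j)+\pi(\mu)=G_r(\{j\})$.

If $Z=\{k\}$, consider the option that starts with $\Serve(k,t_k^*,r-1)$. This call has expense $E\le H_{r-1}(\{k\})$. Afterwards, the restriction of $\mu$ covers all matched agents, and each price has risen by at most $E$ (Lemma~\ref{lem:stable}). By Lemma~\ref{lem:split}, the whole option has expense at most
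\[
E+\big(w(\mu)+\pi(j)+\pi(\mu)+E\big)\le G_r(\{j\}).
\]

For (b), let $G$ be the value of $G_r(O_i)$ just before the call. Consider the start of an iteration, and let $E$ be the expense of the call so far. By Lemmas~\ref{lem:super} and~\ref{lem:stable}, the current estimates satisfy
\[
\sum_{j\in O_i}G'_r(\{j\})\le G'_r(O_i)\le G+4\lambda E .
\]
Every good in $O_i$ is small for $(i,t_i^*)$. Let $a_j=v_i(j\mid S_i)/(\delta t_i^*)$ be the weight that $j$ would receive. By \eqref{eq:sub1},
\[
\sum_{j\in O_i}a_j\ge\frac{1-\delta}{\delta}\ge\frac1{2\delta}.
\]
Thus some $j\in O_i$ with $a_j>0$ has $G_r'(\{j\})/a_j\le2\delta(G+4\lambda E)$. By (a), the iteration succeeds, and its expense per unit of weight received is at most $2\delta(G+4\lambda E)$.

In particular, the final expense $\bar E$ of the call is finite. The total weight received is at most $2$, so
\[
\bar E\le f_i+4\delta G+16\delta\lambda\bar E .
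\]
Since $16\delta\lambda\le1/2$, we obtain $\bar E\le2f_i+8\delta G=H_r(\{i\})$.
\end{proof}

\begin{lemma}\label{lem:phase}
A run with budget $V\ge\OPT$ is not aborted.
\end{lemma}

\begin{proof}
Consider a phase that starts with $u\ge1$ waiting agents. Let
\[
B=\sigma V+n\eta\le\frac u{500}
\qquad\text{and}\qquad
C=\sigma\sum_{i\notin L}c_i(t_i^*).
\]
Then $f(L)+C\le B$.

\emph{The estimate for all light agents.}
In any state, let $\mu^*$ be the restriction of $g^*$ to the matched heavy agents. Then $(L,\mu^*)$ is a plan for $O(L)$, and $w(\mu^*)\le C$. By \eqref{eq:prices},
\[
H_r(L)\le2f(L)+8\delta\big(2\lambda\Psi+C+2H_{r-1}(L)\big)
\le2B+16\delta\lambda\Psi+16\delta H_{r-1}(L).
\]
Since $H_0(L)\le2B+n$ and $16\delta\le1/2$, induction gives
\begin{equation}\label{eq:HL}
H_D(L)\le4B+32\delta\lambda\Psi+(16\delta)^Dn\le4B+\frac\Psi8+\frac1{500}.
\end{equation}
The last inequality uses $\delta\lambda\le1/256$ and $(16\delta)^Dn\le1/(16\lambda)$, where $\lambda\ge48$.

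\emph{The expense of one step.}
We exhibit a step for each waiting agent $i$. If $i$ is light, take $\Serve(i,t_i^*,D)$, whose expense is at most $H_D(\{i\})$.

For the heavy waiting agents, let $Y$ be the set of their goods $g^*(i)$. The pair $(L,\mu^*)$ is also a plan for $Y$. Split it into plans $(Z_i,\mu_i)$ for the singletons $\{g^*(i)\}$. For agent $i$, first call $\Serve(k,t_k^*,D)$ if $Z_i=\{k\}$. Then vacate $g^*(i)$ and match $i$ to it. By Lemmas~\ref{lem:split} and~\ref{lem:expense} and the first bound in \eqref{eq:prices}, this has expense at most
\[
H_D(Z_i)+w(\mu_i)+\frac1{50}+\sigma c_i(t_i^*).
\]

Add these bounds over all waiting agents. The sets $Z_i$ are disjoint and contain no waiting agent, so the terms involving $H_D$ sum to at most $H_D(L)$. The terms $w(\mu_i)+\sigma c_i(t_i^*)$ charge each heavy agent at most once, so they sum to at most $C\le B$. More than $u/4$ agents are waiting. By averaging and \eqref{eq:HL}, some step succeeds with expense at most
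\[
\frac4u\Big(5B+\frac\Psi8+\frac1{500}\Big)+\frac1{50}.
\]

\emph{The whole phase.}
The potential starts at no more than $n\eta$, and there are at most $u$ steps. Its final value $\bar\Psi$ therefore satisfies
\[
\bar\Psi\le n\eta+20B+\frac{\bar\Psi}2+\frac4{500}+\frac u{50}\le\frac{\bar\Psi}2+0.069\,u .
\]
Hence $\bar\Psi<u/4$, and the phase is completed.
\end{proof}

\subsection{Completing the Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:targets}]
If an attainable vector exists, Lemma~\ref{lem:phase} shows that a run with $V\le2\,\OPT$ is completed. Lemmas~\ref{lem:correct} and~\ref{lem:time} give the theorem, with cost at most $500h\cdot\OPT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
If the optimal welfare is zero, any allocation will do. Otherwise, every agent has value at least one in an optimal allocation $\x^*$. Let $K=\max_iv_i([m])$.

Suppose first that $q=-p$ is finite. Give each agent the menu of powers of two in $[1,K]$, with costs $c_i(t)=\lceil(K/t)^q\rceil$. Rounding the values in $\x^*$ down to powers of two shows that
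\[
\OPT\le2^{q+1}K^q\sum_iv_i(\x_i^*)^{-q}.
\]
The allocation from Theorem~\ref{thm:targets} satisfies
\[
\sum_iv_i(\x_i)^{-q}\le\alpha^qK^{-q}\sum_ic_i(t_i)\le1000h\,(2\alpha)^q\sum_iv_i(\x_i^*)^{-q}.
\]
It is therefore a $2\alpha(1000h)^{1/q}$-approximation.

For $p=-\infty$, apply Theorem~\ref{thm:targets} with $T_i=\{t\}$ and unit costs, for each power of two $t\le K$. The best allocation found is a $2\alpha$-approximation.
\end{proof}

\section{Hardness Result: Proof of Theorem~\ref{thm:hard}}\label{sec:hard}

The notation in this section is independent of Sections~\ref{sec:alg} and~\ref{sec:analysis}. Fix $q=-p>0$, and let $\kappa=1+1/q$.

A \emph{layered graph} has layers $U_0,\dots,U_\ell$, where $U_0$ consists of a single root and every arc goes from one layer to the next. It comes with positive integer \emph{demands} $N_1,\dots,N_\ell$. Write $P_s=N_1\cdots N_s$, with $P_0=1$. For $\Lambda\ge1$, a \emph{$\Lambda$-tree} is a subgraph that is a directed tree from the root, in which every vertex of layer $s<\ell$ has at least $N_{s+1}/\Lambda$ children. All its leaves are therefore in $U_\ell$.

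Section~\ref{sec:treewelfare} relates $p$-mean welfare to such trees. Section~\ref{sec:clique} shows that the trees can encode cliques.

\subsection{From Trees to Welfare}\label{sec:treewelfare}

Given a layered graph, create an agent for every vertex outside $U_\ell$ and a good for every vertex other than the root. Let $n$ be the number of agents. Valuations are additive. An agent $u\in U_s$ has value
\begin{itemize}
\item $\lceil n^{1/q}\rceil$ for its own good, if $u$ is not the root;
\item $\lceil P_s^{1/q}\rceil/N_{s+1}$ for the good of each out-neighbor;
\item zero for all other goods.
\end{itemize}
Multiplying all values by $P_\ell$ makes them integers and does not affect approximation ratios. We work with the unscaled values. Maximizing $\M_p$ is equivalent to minimizing
\[
F(\x)=\sum_uv_u(\x_u)^{-q}.
\]

\begin{lemma}\label{lem:welfare}
\leavevmode
\begin{enumerate}
\item[(a)] If there is a $1$-tree, then some allocation has $F(\x)\le\ell+1$.
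\item[(b)] If some allocation has $F(\x)\le B$, where $B\ge1$, then there is a $(2\cdot8^qB)^{\kappa^\ell}$-tree.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), prune the tree so that it meets all demands exactly. It then has $P_s$ vertices in layer $s$. Give each agent in the tree the goods of its children, and give every other agent its own good. The tree contributes at most one to $F$ in each of the layers $0,\dots,\ell-1$. The other agents contribute at most one in total.

For (b), grow a tree from the root by letting the children of $u$ be the out-neighbors whose goods lie in $\x_u$. Each good has at most one owner, so this is indeed a tree. No agent in it holds its own good.

Define $\theta_0=1$ and
\[
\rho_s=2(2B/\theta_s)^{1/q},\qquad\theta_{s+1}=\frac{\theta_s}{4\rho_s}.
\]
Call a tree vertex in layer $s<\ell$ \emph{poor} if it has fewer than $N_{s+1}/\rho_s$ children. Its value is then less than $2P_s^{1/q}/\rho_s$, so it contributes more than $2B/(\theta_sP_s)$ to $F$. Layer $s$ therefore has at most $\theta_sP_s/2$ poor vertices.

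Call all tree vertices in layer $\ell$ \emph{alive}. Working upwards, call a tree vertex in layer $s$ alive if it has at least $N_{s+1}/(2\rho_s)$ alive children, and \emph{dead} otherwise.

Suppose that the root is dead. We claim that every layer $s$ then has at least $\theta_sP_s$ dead vertices. This holds for $s=0$. If it holds for some $s<\ell$, then at least $\theta_sP_s/2$ vertices of layer $s$ are dead and not poor. Each of them has at least $N_{s+1}/(2\rho_s)$ dead children. Layer $s+1$ thus has at least
\[
\frac{\theta_sP_s}{2}\cdot\frac{N_{s+1}}{2\rho_s}=\theta_{s+1}P_{s+1}
\]
dead vertices. This proves the claim, which is impossible for $s=\ell$.

Hence the root is alive. The vertices reachable from it through alive vertices form a $(1/\theta_\ell)$-tree, since $2\rho_s\le1/\theta_\ell$ for every $s<\ell$. Finally, with $K=2\cdot8^qB$, the recurrence reads $K/\theta_{s+1}=(K/\theta_s)^\kappa$. Thus $1/\theta_\ell\le K^{\kappa^\ell}$.
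\end{proof}

The loss in (b) is doubly exponential in the depth. We therefore need layered graphs whose depth depends only on the clique size, and whose gap is polynomial in the size of the input.

\subsection{From Cliques to Trees}\label{sec:clique}

\begin{lemma}\label{lem:clique}
Let $k\ge2$, $\ell=k(k+1)$ and $\gamma=1/(28800k^2\ell)$. Let $\mathcal G$ be a simple graph on $\nu\ge\nu_0(k)$ vertices, where $\nu_0$ is a suitable computable function. In time $\nu^{O(1)}$, with an absolute constant in the exponent, one can construct a layered graph with layers $U_0,\dots,U_\ell$ such that:
\begin{enumerate}
\item[(a)] it has at most $\nu^4$ vertices, $|U_1|=\nu$, and $P_\ell\le\nu^4$;
\item[(b)] if $\mathcal G$ has a $k$-clique, then there is a $1$-tree;
\item[(c)] if $\mathcal G$ has no $k$-clique, then there is no $\nu^\gamma$-tree.
\end{enumerate}
\end{lemma}

\begin{proof}
Throughout, $\nu$ is sufficiently large in terms of $k$. All thresholds involved are computable.

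\paragraph{Representing vertices by permutations}
Let $b$ be the least even integer with $b\ge64$ and $b^{b/4}\ge\nu$. Then $b=o(\log\nu)$ and $b!\le\nu^{O(1)}$. At most $2^b(b/2)!$ permutations of $[b]$ differ from a given one in fewer than $b/2$ positions. A greedy scan of all permutations therefore finds at least
\[
\frac{b!}{2^b(b/2)!}\ge(b/8)^{b/2}\ge b^{b/4}\ge\nu
\]
permutations that pairwise differ in at least $b/2$ positions.

Put $C=288k^2$, and let $d$ be the least multiple of $b$ with $d\ge(\log\nu)/C$. Repeat each permutation on $d/b$ disjoint blocks. This gives a permutation $\tau_x$ of $[d]$ for each vertex $x$ of $\mathcal G$, and any two of them differ in at least $d/2$ positions.

\paragraph{The construction}
Let $\Sigma$ be an alphabet of size $Q=2^{144}$. We describe a process with $\ell$ steps. Its state consists of a \emph{register} for each ordered pair $(i,j)$ of distinct elements of $[k]$, together with a list of at most two \emph{held} vertices of $\mathcal G$. Initially the registers are blank and no vertex is held.

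For $i=1,\dots,k$, the process performs the following two steps.
\begin{enumerate}
\item \emph{Select} (demand $1$). Choose a vertex $x_i$ and hold it.
\item \emph{Write} (demand $Q^{d(k-1)}$). For each $j\ne i$, choose a string $z\in\Sigma^d$. Store $(z,w)$ in register $(i,j)$, where $w\in\Sigma^d$ is defined by $w(\tau_{x_i}(a))=z(a)$ for $a\in[d]$. Then forget $x_i$.
\end{enumerate}
Next, for each pair $i<j$ in a fixed order, it performs two more steps.
\begin{enumerate}
\setcounter{enumi}{2}
\item \emph{Claim} (demand $1$). Choose an ordered pair $(x_{ij},x_{ji})$ of adjacent vertices and hold it.
\item \emph{Test} (demand $4^d$). For register $(i,j)$, with content $(z,w)$, choose a set $J\subseteq[d]$ and let $J'=\tau_{x_{ij}}([d]\setminus J)$. Let $y\in\Sigma^d$ consist of the symbols of $z$ on $J$, followed by the symbols of $w$ on $J'$, each in increasing order of position. Replace the content by $(J,y)$. Do the same for register $(j,i)$, with the vertex $x_{ji}$ and a separately chosen set. Then forget both vertices.
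\end{enumerate}
Layer $U_s$ consists of all states of the form reached after $s$ steps, and the arcs are the possible transitions. The two ends of an arc determine the choice made in that step. A path from the root therefore determines all choices made along it.

A register has at most $Q^{2d}$ possible contents in any given layer. The number of vertices is thus at most
\[
(\ell+1)\nu^22^{Cd}\le(\ell+1)\nu^32^{Cb}\le\nu^4 .
\]
Also $P_\ell=(2Q)^{dk(k-1)}\le2^{Cd}\le\nu^4$. This proves (a) and the bound on the running time.

\paragraph{Completeness}
On a given path, call register $(i,j)$ \emph{honest} if $x_{ij}=x_i$. For an honest register, $y$ is a rearrangement of $z$, and the rearrangement is determined by $x_i$ and $J$.

Suppose $x_1,\dots,x_k$ form a clique. Use these vertices in all Select and Claim steps, so that every register is honest. Take all choices in the Write and Test steps. With the clique fixed, each state reached determines all the strings $z$ and sets $J$ chosen so far. Distinct paths therefore never meet, and they form a $1$-tree. This proves (b).

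\paragraph{Soundness}
Suppose that $\mathcal G$ has no $k$-clique and that there is a $\Lambda$-tree with $\Lambda=\nu^\gamma$. Note that $\Lambda\le2^{d/(100\ell)}$. Walk from the root to a leaf, choosing a uniformly random child in the tree at each step. In step $s$, each child is chosen with probability at most $\Lambda/N_s$. Each vertex of the tree determines the path leading to it, including the choices that the process has forgotten.

For register $(i,j)$, the string $y$ uses only the symbols of $z$ in the positions
\[
J\cup\tau_{x_i}^{-1}(J')=J\cup\psi([d]\setminus J),
\qquad\text{where }\psi=\tau_{x_i}^{-1}\circ\tau_{x_{ij}} .
\]
Call the register \emph{exposed} if this set has size at most $d-d/48$.

If all registers on a path were honest, then $x_1,\dots,x_k$ would form a clique. Every path therefore has a dishonest register. By considering one whose first index is smallest, we see that one of the following events occurs.
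\begin{itemize}
\item $\mathcal E_0$: some register is dishonest and not exposed.
\item $\mathcal E_i$, for $i\in[k]$: all registers with first index less than $i$ are honest, and some register $(i,j)$ is exposed.
\end{itemize}
We show that their probabilities sum to less than one.

\emph{The event $\mathcal E_0$.}
Condition on the walk up to and including the Claim step of register $(i,j)$, and suppose that this register is dishonest. Then $\psi$ is fixed and moves at least $d/2$ points. A cycle of length $c\ge2$ contains at least $c/3$ disjoint pairs $(a,\psi(a))$, so there are at least $d/6$ such disjoint pairs in total.

If $a\in J$ and $\psi(a)\notin J$, then $\psi(a)$ lies outside $J\cup\psi([d]\setminus J)$. For a uniformly random $J$, this happens independently with probability $1/4$ for each of the disjoint pairs. The expected number of occurrences is at least $d/24$. By the Chernoff bound, at most an $e^{-d/192}$ fraction of the sets $J$ fail to expose the register. The walk takes each of the $4^d$ choices in the Test step with probability at most $\Lambda/4^d$. Since $\ell\ge6$,
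\[
\Pr[\mathcal E_0]\le k^2\Lambda e^{-d/192}\le k^22^{-d/300}.
\]

\emph{The event $\mathcal E_i$.}
Condition on the tree vertex $u$ reached just after $x_i$ is selected. The product of the remaining demands is
\[
R=2^{dk(k-1)}\,Q^{d(k-1)(k-i+1)} .
\]
Each leaf below $u$ is reached by a unique path in the tree, so it has conditional probability at most $\Lambda^\ell/R$. We count the final states that can occur under $\mathcal E_i$.
\begin{itemize}
\item There are $2^{dk(k-1)}$ possibilities for all the sets $J$, and fewer than $k$ possibilities for an exposed register $(i,j)$. Fix these.
\item For a register with first index $i'<i$, the vertex $u$ determines $x_{i'}$ and $z$. The register is honest, so its string $y$ is determined.
\item For the exposed register, there are at most $2^d$ possibilities for $J'$. Given $x_i$, $J$ and $J'$, its string $y$ is determined by at most $d-d/48$ symbols of $z$. This leaves at most $2^dQ^{d-d/48}$ possibilities.
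\item Each of the other $(k-1)(k-i+1)-1$ registers has at most $Q^d$ possible strings $y$.
\end{itemize}
There are thus at most $k2^dQ^{-d/48}R=k2^{-2d}R$ such final states. Since $\Lambda^\ell\le2^d$, we get $\Pr[\mathcal E_i]\le k2^{-d}$.

Altogether, $1\le k^22^{-d/300}+k^22^{-d}$. This is false for large $\nu$, because $d\ge(\log\nu)/C$. This proves (c).
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $(\mathcal G,k)$ be a clique instance with $k\ge2$. Let $\ell$ and $\gamma$ be as in Lemma~\ref{lem:clique}, and set
\[
\zeta=\gamma\kappa^{-\ell},\qquad\varepsilon=\frac{\zeta}{8q}.
\]
By adding isolated vertices, we may assume that $\nu$ exceeds any given computable function of $k$. Apply Lemma~\ref{lem:clique}, followed by the construction of Section~\ref{sec:treewelfare}. The resulting instance has $\nu\le n\le\nu^4$ and $m\le\nu^4$. After scaling, its values are integers of size $O(\nu^{4+4/q})$.

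Put $B=\nu^\zeta/(2\cdot8^q)$, which is at least one for large $\nu$. If $\mathcal G$ has no $k$-clique, then every allocation has $F(\x)>B$. Indeed, Lemma~\ref{lem:welfare}(b) would otherwise give a $\nu^\gamma$-tree. If $\mathcal G$ has a $k$-clique, then by Lemma~\ref{lem:welfare}(a), every $n^\varepsilon$-approximate allocation satisfies
\[
F(\x)\le(\ell+1)n^{\varepsilon q}\le(\ell+1)\nu^{\zeta/2}\le B/2
\]
for large $\nu$. An $n^\varepsilon$-approximation therefore decides the clique instance.

Since $p$ is fixed, $\varepsilon$ depends only on $k$. An algorithm with running time $f(\varepsilon)|\mathcal I|^{O(1)}$ would thus imply $\FPT=\Wone$. So would a polynomial-time $n^{o(1)}$-approximation, after padding $\mathcal G$ until its ratio is at most $n^\varepsilon$.
\end{proof}

\section{Concluding Remarks}

For every finite $p<0$, the $p$-mean welfare can be approximated in polynomial time within $O(n^\varepsilon)$ for each fixed $\varepsilon>0$, but not within $n^{o(1)}$ unless $\FPT=\Wone$. The answer is the same for additive and for submodular valuations. Under this assumption, the constant-factor guarantees for Nash social welfare do not extend to any finite negative exponent.

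Two quantitative questions remain. Our bounds show that the exponent of the running time must grow as $\varepsilon\to0$, but they do not determine the rate. It would also be useful to remove the logarithmic loss in cost from Theorem~\ref{thm:targets}. That would make the ratio in Theorem~\ref{thm:alg} independent of $p$.

\end{document}
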